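\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\der}{{\mathrm d}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\left\langle #1,#2 \right\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Marked length spectrum rigidity in higher rank]{X-ray tomography and local marked length spectrum rigidity in higher rank}
\author{Claude}
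\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a Riemannian metric on a closed manifold is close to a locally symmetric metric of higher rank and has the same marked length spectrum, then the two metrics are isometric. Here the universal cover is irreducible and of noncompact type, and nothing is assumed about the curvature or the geodesic flow of the perturbed metric. We also prove H\"older stability with every exponent less than one, and solenoidal injectivity of the X-ray transform over closed geodesics for tensor fields of all orders.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold. Its marked length spectrum is the function
\begin{equation}
L_g(\gamma)=\min\{\operatorname{length}_g(c): c\text{ is a loop freely homotopic to }\gamma\}
\end{equation}
of $\gamma\in\pi_1(M)\setminus\{1\}$. Pulling~$g$ back by a diffeomorphism homotopic to the identity does not change~$L_g$, so the metric can be recovered at most up to this gauge. Burns and Katok~\cite{BK} conjectured that in negative curvature there is no other obstruction. Guillarmou and Lefeuvre~\cite{GL} proved this for metrics close to each other, and their proof works near every nonpositively curved metric whose geodesic flow is Anosov.

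We study the problem at the basic nonpositively curved metrics whose geodesic flow is not Anosov. Throughout the paper $(M,g_0)$ is a closed manifold whose universal cover~$\widetilde M$ is an \emph{irreducible symmetric space of noncompact type and of rank $r\geq2$}. Compact quotients of $SL(3,\R)/SO(3)$ are examples. Suppose that~$g$ is close to~$g_0$ and $L_g=L_{g_0}$. Must~$g$ be isometric to~$g_0$? We prove that it must.

The corresponding linear problem concerns the X-ray transform
\begin{equation}
I_mf(c)=\frac1\ell\int_0^\ell f(\dot c(s),\dots,\dot c(s))\,\der s
\end{equation}
of a symmetric $m$-tensor field~$f$, where~$c$ is a closed unit speed geodesic of length~$\ell$. The transform annihilates the potential fields~$\der v$, where~$\der$ is the symmetrized covariant derivative. We prove that it annihilates nothing else.

In higher rank the closed geodesics come in continuous families which fill flat tori, and~$L_g$ only records the shortest curve that survives a perturbation. Structural stability and the Liv\v sic theorem are not available for the geodesic flow. We replace them with the method that Ilmavirta and M\"onkk\"onen~\cite{IM} used for one-forms in~$\R^n$. They restrict the form to flat planes and use the curl to turn its line integrals into those of a scalar function. A scalar theorem makes the curl vanish on each plane, an open set of planes through a point determines the curl at that point, and the Poincar\'e lemma produces the potential.

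We follow these steps with closed flat tori in place of planes and the Saint-Venant operator in place of the curl. Two things have to be added. One is a Poincar\'e lemma for fields which are only known to be closed along flats. The other is a quantitative version of the scalar step that uses only the shortest curves and loses only a power of the size of the torus.

The results are stated in section~\ref{sec:main} and compared with earlier work in section~\ref{sec:related}. Section~\ref{sec:prelim} collects notation and the theorems we quote, and section~\ref{sec:proofs} contains the proofs.

\subsection{Main results}
\label{sec:main}

We write $\norm{\cdot}_j$ for the $C^j$ norm defined by~$g_0$. For symmetric two-tensors $\norm{\cdot}_0$ is the supremum of the operator norm.

We begin with the linear problem.

\begin{theorem}
\label{thm:linear}
Let $m\geq0$ and let~$f$ be a smooth symmetric $m$-tensor field on $(M,g_0)$. Then $I_mf$ vanishes on all closed geodesics if and only if $f=\der v$ for a smooth symmetric $(m-1)$-tensor field~$v$. For $m=0$ this means $f=0$.
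\end{theorem}

The main result is the following rigidity theorem.

\begin{theorem}
\label{thm:rigidity}
There are $N\in\mathbb N$ and $\eps>0$ with the following property. If~$g$ is a smooth metric on~$M$ with $\norm{g-g_0}_N<\eps$ and $L_g=L_{g_0}$, then $\phi^*g=g_0$ for a diffeomorphism~$\phi$ homotopic to the identity.
\end{theorem}

\begin{remark}
A curvature assumption on~$g$ would remove the content of the theorem. By the rigidity theorem of Gromov and Eberlein~\cite{BGS,E83}, every nonpositively curved metric on~$M$ is isometric to a multiple of~$g_0$. No metric on~$M$ has an Anosov geodesic flow, because $\pi_1(M)$ contains~$\Z^2$~\cite{Kl}.
\end{remark}

Theorem~\ref{thm:rigidity} is a special case of a stability estimate.

\begin{theorem}
\label{thm:stability}
Let $j\in\mathbb N$ and $0<\kappa<1$. There are $N\in\mathbb N$ and $\eps,C>0$ such that every smooth metric~$g$ with $\norm{g-g_0}_N<\eps$ admits a $C^{j+1}$ diffeomorphism~$\phi$, homotopic to the identity, for which
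\begin{equation}
\norm{\phi^*g-g_0}_j\leq C\sup_{\gamma\neq1}\abs{\frac{L_g(\gamma)}{L_{g_0}(\gamma)}-1}^{\kappa}.
\end{equation}
\end{theorem}

It also follows that the geodesic flow determines the metric locally.

\begin{corollary}
\label{cor:conjugacy}
Let~$N$ and~$\eps$ be as in theorem~\ref{thm:rigidity} and let $\norm{g-g_0}_N<\eps$. If a homeomorphism between the unit tangent bundles conjugates the geodesic flows of~$g$ and~$g_0$, preserving time, then~$g$ is isometric to~$g_0$.
\end{corollary}

The nonlinear results are local, and the proof gives a large~$N$. We do not treat metrics far from~$g_0$ or reducible universal covers.

\subsection{Related results}
\label{sec:related}

The marked length spectrum determines a negatively curved surface by the theorems of Otal~\cite{O} and Croke~\cite{C}. This was extended to Anosov surfaces in~\cite{GLP}. Bangert~\cite{Ba} proved that flat two-tori are determined by it. Hamenst\"adt~\cite{H}, using~\cite{BCG}, proved rigidity of locally symmetric spaces of rank one among negatively curved metrics. Local rigidity and stability in all dimensions were obtained in the Anosov setting in~\cite{GL,GKL}. Our last step, which combines a solenoidal gauge, a superlinear error term and interpolation, is taken from~\cite{GL}.

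The closest result in higher rank that we know of is due to Croke, Eberlein and Kleiner~\cite{CEK}. They proved that conjugate geodesic flows force isometry when both metrics have nonpositive curvature and one has rank at least two. Corollary~\ref{cor:conjugacy} removes the curvature assumption near~$g_0$, and theorem~\ref{thm:rigidity} replaces the conjugacy with the lengths of shortest curves. To our knowledge neither statement was known for any of the manifolds considered here.

Solenoidal injectivity over closed geodesics goes back to Guillemin and Kazhdan~\cite{GK}. Croke and Sharafutdinov~\cite{CS} proved it for all orders in negative curvature; see~\cite{DS,PSU} for Anosov manifolds. These proofs start from the Liv\v sic theorem. In the proof of theorem~\ref{thm:linear} its role is played by the cocycle rigidity theorem of Katok and Spatzier~\cite{KS}. The orders $m\leq1$ follow quickly from known results, and the new content is in $m\geq2$.

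Tensor tomography on flat tori is solved by Fourier series~\cite{Mi,Il}. Restriction to flat tori and other totally geodesic submanifolds is also central in the work of Gasqui, Goldschmidt and Eastwood on symmetric spaces of compact type~\cite{GG,EG}. The method of~\cite{IM} was extended to higher order tensors in~$\R^n$, by means of the Saint-Venant operator, in~\cite{AKS}. The density of closed flats is due to Mostow~\cite{Mo}. Our quantitative version combines mixing, a closing lemma and Selberg's compactness argument~\cite{Se}. Related estimates for periodic torus orbits can be found in~\cite{ELMV}.

\section{Preliminaries}
\label{sec:prelim}

We refer to~\cite{E96} for symmetric spaces and to~\cite{Sh} for tensor tomography. The letter~$C$ denotes positive constants which may change from line to line. They never depend on the perturbation or on the flat under consideration.

\subsection{Tensor fields and flats}

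Write $\widetilde M=G/K$, where~$G$ is the identity component of the isometry group and~$K$ fixes a point~$o$. The group~$G$ is simple with trivial center, and $n=\dim M\geq5$. We identify $T_o\widetilde M$ with the space~$\fp$ of the Cartan decomposition. The group~$K$ is connected and acts irreducibly on~$\fp$, and we write this action as $x\mapsto kx$.

Fix a maximal abelian subspace $\fa\subset\fp$, so that $\dim\fa=r$. Let $A=\exp\fa$ and let~$Z$ be the centralizer of~$\fa$ in~$K$. The map
\begin{equation}
\label{eq:polar}
K\times\fa\to\fp,\qquad (k,\xi)\mapsto k\xi
\end{equation}
is onto. A vector $\xi\in\fa$ is regular if no root vanishes on it. In that case~\eqref{eq:polar} is a submersion at $(k,\xi)$, and the centralizer of~$\xi$ in~$G$ is~$ZA$.

The group $\Gamma=\pi_1(M)\cap G$ has finite index in~$\pi_1(M)$ and is a torsion-free cocompact lattice in~$G$. In the lemmas of section~\ref{sec:proofs} we assume that $M=\Gamma\backslash G/K$. In the proofs of the theorems we lift to this finite cover. Lifting preserves the lengths, since $L_g(\gamma)=\min_{x\in\widetilde M}\dist_g(x,\gamma x)$.

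Let $Y=\Gamma\backslash G$, with its invariant probability measure and the distance induced by a left-invariant metric on~$G$. For $x\in\fp$ let~$\partial_x$ be differentiation along the curves $s\mapsto y\exp(sx)$. A symmetric $m$-tensor field on~$M$ is the same as a function $f(y,x)$ on $Y\times\fp$ which is a homogeneous polynomial of degree~$m$ in~$x$ and satisfies $f(yk,x)=f(y,kx)$. In this notation $\der f(y,x)=\partial_xf(y,x)$. Fields independent of~$y$ are parallel. Every smooth field has an $L^2$-orthogonal decomposition $f=f^{\mathrm s}+\der v$ with $\diver f^{\mathrm s}=0$~\cite{CS}, and fields with zero divergence are called solenoidal.

Each $y\in Y$ defines a flat, namely the totally geodesic isometric immersion $\fa\ni t\mapsto y\exp(t)K\in M$. The pullback of~$f$ to it is
\begin{equation}
f_y(t,\xi)=f(y\exp t,\xi),\qquad t,\xi\in\fa.
\end{equation}
It is periodic under the group $\Lambda_y=\{\lambda\in\fa:y\exp\lambda\in yZ\}$. If $y=\Gamma u$, then $\lambda\in\Lambda_y$ means that some $\gamma\in\Gamma$ satisfies $u^{-1}\gamma u\in Z\exp\lambda$. For $\lambda\neq0$ the lines $t+\R\lambda$ then project to closed geodesics in the class of~$\gamma$, and $L_{g_0}(\gamma)=\abs\lambda$. In particular $\abs\lambda\geq1/C$. We call~$y$ \emph{periodic} if $\T_y=\fa/\Lambda_y$ is compact.

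\subsection{The curl on a flat}

Let~$\varphi$ be a symmetric $m$-tensor field on the Euclidean space~$\fa$. Its curl, or Saint-Venant tensor, is
\begin{equation}
W\varphi(t;\xi,\eta)=\sum_{j=0}^m(-1)^j\binom mj\partial_\eta^{m-j}\partial_\xi^j\,\varphi(t;\xi^{m-j},\eta^j).
\end{equation}
Here the derivatives act on~$t$, and~$\varphi$ is evaluated as a multilinear form on $m-j$ copies of~$\xi$ and~$j$ copies of~$\eta$. For $m=1$ this is the exterior derivative, and for $m=0$ it is the identity.

\begin{lemma}[{\cite[Section 2.2]{Sh}}]
\label{lem:saintvenant}
Let $m\geq1$. A smooth symmetric $m$-tensor field~$\varphi$ on~$\fa$ satisfies $W\varphi=0$ if and only if $\varphi=\der v$ for a smooth field~$v$. If $\der v=0$ for a field~$v$ of order $m-1$, then its components are polynomials of degree at most $m-1$.
\end{lemma}

Suppose that~$\varphi$ is periodic under a lattice~$\Lambda$. For $\lambda\in\Lambda\setminus\{0\}$ put
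\begin{equation}
I\varphi(t,\lambda)=\int_0^1\varphi(t+s\lambda,\lambda/\abs\lambda)\,\der s.
\end{equation}
The average of the scalar function $W\varphi(\,\cdot\,;\lambda/\abs\lambda,\eta)$ over the same closed geodesic is $\partial_\eta^mI\varphi(t,\lambda)$. For $m=1$ this is the consequence of Stokes' theorem used in~\cite{IM}. We use the relation in its Fourier form. Let $\Lambda^*=\{\nu\in\fa^*:\nu(\Lambda)\subset2\pi\Z\}$ and write $\varphi(t,\xi)=\sum_{\nu\in\Lambda^*}e^{i\nu(t)}\hat\varphi(\nu,\xi)$. Then
\begin{align}
\label{eq:fourierI}
I\varphi(t,\lambda)&=\sum_{\nu(\lambda)=0}e^{i\nu(t)}\hat\varphi(\nu,\lambda/\abs\lambda),\\
\label{eq:fourierW}
W\varphi(t;\xi,\eta)&=i^m\sum_{\nu}e^{i\nu(t)}\hat\varphi\big(\nu,\nu(\eta)\xi-\nu(\xi)\eta\big).
\end{align}
Both involve only the restriction of $\hat\varphi(\nu,\cdot)$ to $\ker\nu$. For every $\nu\in\Lambda^*$ the directions of nonzero lattice vectors in $\ker\nu$ are dense in the unit sphere of $\ker\nu$, which is nonempty because $r\geq2$.

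For a field~$f$ on~$M$ we collect the curls along all flats into the function
\begin{equation}
\W f(y;\xi,\eta)=Wf_y(0;\xi,\eta).
\end{equation}
We write $\norm{\W f}_\infty$ for its supremum over $y\in Y$ and unit vectors $\xi,\eta\in\fa$.

\subsection{Quoted results}

The first lemma collects three facts about the flows on~$Y$. Part~(c) is the cocycle rigidity theorem for Weyl chamber flows, applied to the cocycle $(y,t)\mapsto\int_0^1\omega(y\exp(st),t)\,\der s$.

\begin{lemma}
\label{lem:dynamics}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(Moore~\cite{Moore})} If $w\in C^\infty(Y)$ and $\partial_xw=0$ for some nonzero $x\in\fp$, then~$w$ is constant.
\item[(b)] \textup{(Exponential mixing~\cite{KS,KM})} For each nonzero $H\in\fa$ there are $C,\theta,j>0$ such that all real $w\in C^\infty(Y)$ and $T\geq0$ satisfy
\[
\abs{\int_Yw(y)w(y\exp(TH))\,\der y-\Big(\int_Yw\Big)^2}\leq Ce^{-\theta T}\norm w_{C^j}^2.
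\]
\item[(c)] \textup{(Katok and Spatzier~\cite{KS})} Let $\omega(y,\xi)$ be smooth and $Z$-invariant in $y\in Y$ and linear in $\xi\in\fa$. If $\partial_\xi\omega(\cdot,\eta)=\partial_\eta\omega(\cdot,\xi)$ for all $\xi,\eta\in\fa$, then $\omega(\cdot,\xi)=\partial_\xi w+c(\xi)$ for some smooth $Z$-invariant function~$w$ and some $c\in\fa^*$.
\end{enumerate}
\end{lemma}

A function on the unit tangent bundle~$SM$ has degree~$l$ if it is a spherical harmonic of degree~$l$ on each fiber. The geodesic vector field splits as $X=X_++X_-$, where~$X_\pm$ changes the degree by~$\pm1$.

\begin{lemma}[{\cite[Section 5]{PSU}}]
\label{lem:beurling}
On a closed manifold of nonpositive curvature and dimension at least four, every smooth function~$w$ on~$SM$ of a fixed degree satisfies $\norm{X_-w}_{L^2}\leq\norm{X_+w}_{L^2}$.
\end{lemma}

The last lemma is Ebin's slice theorem in the form used in~\cite[Section 4]{GL}. The metric~$g_0$ has no nonzero Killing fields, since its Ricci curvature is negative.

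\begin{lemma}[{\cite{Eb,GL}}]
\label{lem:gauge}
Let $N\geq2$ and $\eps>0$. If~$g$ is smooth and $\norm{g-g_0}_{N+2}$ is small enough, there is a $C^{N+1}$ diffeomorphism~$\phi$ homotopic to the identity such that $h=\phi^*g-g_0$ is solenoidal with respect to~$g_0$ and $\norm h_N<\eps$.
\end{lemma}

\section{Proofs of the main results}
\label{sec:proofs}

We first show that every flat is close to a closed flat of controlled size. We then prove the linear theorem, and finally make its proof quantitative.

\subsection{Closed flats of polynomial size}

\begin{lemma}
\label{lem:flats}
There are $\eps_0\in(0,1)$ and $C_0>0$ such that for all $y\in Y$ and $0<\eps\leq\eps_0$ there is a periodic $y'\in Y$ with $\dist(y,y')\leq\eps$ and $\diam\T_{y'}\leq\eps^{-C_0}$.
\end{lemma}

\begin{proof}
It is enough to obtain $\dist(y,y')\leq C\eps$. Write $y=\Gamma u$ and fix a regular unit vector $H\in\fa$. Take a function $w\geq0$ supported in the $\eps$-ball around~$y$, with $\int w\geq\eps^{\dim G}/C$ and $\norm w_{C^j}\leq C\eps^{-j}$. By lemma~\ref{lem:dynamics}(b) its correlation is positive at time $T=C_1\log(1/\eps)$, where~$C_1$ is a large constant. Put $a=\exp(TH)$. There are then $\gamma\in\Gamma$ and $b_1,b_2\in G$ within distance~$\eps$ of the identity such that $ub_1a=\gamma ub_2$. With $b=b_2^{-1}b_1$ this reads
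\begin{equation}
(ub_2)^{-1}\gamma(ub_2)=ba.
\end{equation}

We next conjugate~$ba$ into~$ZA$. Let~$N^+$ and~$N^-$ be the unipotent subgroups which are expanded and contracted by conjugation with~$a$. Define $\Psi_T\colon N^+\times N^-\times ZA\to G$ by
\begin{equation}
\Psi_T(n_+,n_-,l)=(a^{-1}n_+a)\,n_-\,l\,(an_-a^{-1})^{-1}\,n_+^{-1}.
\end{equation}
This map sends $(1,1,1)$ to~$1$. As $T\to\infty$ it converges in~$C^2$ on compact sets to $(n_+,n_-,l)\mapsto n_-ln_+^{-1}$, which is a local diffeomorphism at $(1,1,1)$. For small~$\eps$ the inverse function theorem therefore gives a solution of $\Psi_T(n_+,n_-,l)=b$ within distance~$C\eps$ of $(1,1,1)$. For $b_3=(a^{-1}n_+a)n_-$ this equation says that $b\,a\,b_3=b_3\,l\,a$. Thus $u'=ub_2b_3$ is within distance~$C\eps$ of~$u$, and
\begin{equation}
u'^{-1}\gamma u'=z\exp H',\qquad z\in Z,\quad H'\in\fa,\quad\abs{H'-TH}\leq C\eps.
\end{equation}
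The vector~$H'$ is regular. An element commuting with $z\exp H'$ commutes with its hyperbolic part $\exp H'$, so the centralizer of~$\gamma$ is contained in $u'ZAu'^{-1}$. Let $y'=\Gamma u'$.

It remains to bound the size of~$\T_{y'}$. Fix a compact set $\Omega\subset G$ with $\Gamma\Omega=G$. For $t\in\fa$ write $u'\exp t=\gamma_t\omega_t$ with $\gamma_t\in\Gamma$ and $\omega_t\in\Omega$. The element
\begin{equation}
\label{eq:conjugate}
\gamma_t^{-1}\gamma\gamma_t=\omega_t\,z\exp(H')\,\omega_t^{-1}
\end{equation}
belongs to~$\Gamma$ and moves~$o$ by at most $T+C$. Volumes of balls grow at most exponentially, so it takes at most $\eps^{-C}$ values as~$t$ varies.

Suppose that~$t$ and~$t'$ give the same value in~\eqref{eq:conjugate}. Then $\gamma_t\gamma_{t'}^{-1}$ commutes with~$\gamma$, and hence equals $u'z'\exp(\lambda)u'^{-1}$ with $z'\in Z$ and $\lambda\in\Lambda_{y'}$. Consequently $u'\exp(t'+\lambda)o=\gamma_t\omega_{t'}o$, while $u'\exp(t)o=\gamma_t\omega_to$. This gives
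\[
\abs{t-t'-\lambda}=\dist(\omega_to,\omega_{t'}o)\leq C.
\]
The connected space~$\T_{y'}$ is thus covered by at most $\eps^{-C}$ balls of radius~$C$, and the claim follows.
\end{proof}

\subsection{Proof of solenoidal injectivity}

The following lemma takes the place of the Poincar\'e lemma in~\cite{IM}.

\begin{lemma}[Poincar\'e lemma along flats]
\label{lem:poincare}
Let~$f$ be a smooth symmetric $m$-tensor field on~$M$, where $m\geq1$. If $\W f=0$, then $f=\der v+p$, where~$v$ is smooth and~$p$ is parallel.
\end{lemma}

\begin{proof}
The mean $p(x)=\int_Yf(y,x)\,\der y$ is a parallel field with $\W p=0$. We subtract it and assume that $f(\cdot,x)$ has zero mean for every~$x$.

\emph{Step 1: A potential along the flats.} Let~$\mathcal E$ be the space of smooth $Z$-invariant functions on~$Y$ with zero mean, and let~$\nabla$ denote the differential in the directions of~$\fa$. By lemma~\ref{lem:dynamics}(a), $\nabla$ is injective on~$\mathcal E$.

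Suppose that $j\geq1$, that $\omega_j\in\mathcal E\otimes S^j\fa^*$, and that $\nabla\omega_j$ is fully symmetric. Apply lemma~\ref{lem:dynamics}(c) to the first argument of~$\omega_j$, with the others fixed. The constant term vanishes because~$\omega_j$ has zero mean, and the primitive in~$\mathcal E$ is unique. Hence $\omega_j=\nabla\omega_{j-1}$ for some $\omega_{j-1}\in\mathcal E\otimes S^{j-1}\fa^*$. Since $\nabla\omega_{j-1}$ is symmetric, we can iterate and obtain $\omega_j=\nabla^j\omega_0$ with $\omega_0\in\mathcal E$.

By the second part of lemma~\ref{lem:saintvenant}, $\der$ is injective on fields of order $m-1$ on~$\fa$ whose components are homogeneous polynomials of degree~$m$. A left inverse gives a linear map~$B$ such that $\nabla^mv=B\nabla^{m-1}\der v$ for all smooth fields~$v$ of order $m-1$ on~$\fa$. Restrict~$f$ to $Y\times\fa$ and put
\[
\omega=B\nabla^{m-1}f\in\mathcal E\otimes S^m\fa^*\otimes S^{m-1}\fa^*.
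\]
For each~$y$ we have $Wf_y=0$, so $f_y=\der v_y$ by lemma~\ref{lem:saintvenant}. Along the flat of~$y$ we therefore have $\omega=\nabla^mv_y$, and $\nabla\omega$ is symmetric in its first $m+1$ arguments. The previous paragraph gives $u\in\mathcal E\otimes S^{m-1}\fa^*$ with $\nabla^mu=\omega$. Along each flat $\nabla^m(u-v_y)=0$, so $\nabla^{m-1}(\der u-f)=0$. Injectivity of~$\nabla$ yields
\begin{equation}
\label{eq:flatpotential}
\partial_\xi u(y,\xi)=f(y,\xi),\qquad y\in Y,\quad\xi\in\fa.
\end{equation}

\emph{Step 2: The transport equation.} For a unit vector $x=k\xi\in\fp$ put $U(y,x)=u(yk,\xi)$. By~\eqref{eq:flatpotential}, $U(\cdot,x)$ is a smooth solution of $\partial_xU(\cdot,x)=f(\cdot,x)$ with zero mean. Such a solution is unique by lemma~\ref{lem:dynamics}(a), so~$U$ does not depend on the choice of~$k$ and~$\xi$. We have $U(yk,x)=U(y,kx)$, so~$U$ is a function on~$SM$, and $XU=f$. Moreover $U(y,-x)=(-1)^{m-1}U(y,x)$. On unit vectors the map~\eqref{eq:polar} is a continuous surjection of compact spaces. Hence~$U$ and all its derivatives in~$y$ are continuous in $(y,x)$. We will not need derivatives in~$x$.

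\emph{Step 3: The solution has finite degree.} Expand $U=\sum_lU_l$ in spherical harmonics in~$x$. Each~$U_l$ is smooth on~$SM$. If $e_1,\dots,e_n$ is an orthonormal basis of~$\fp$, then $X=\sum_ix_i\partial_{e_i}$, and each $\partial_{e_i}$ commutes with the expansion. As $\partial_{e_i}U\in L^2$, we obtain
\[
\norm{X_+U_l}_{L^2}\leq\norm{XU_l}_{L^2}\leq\sum_i\norm{(\partial_{e_i}U)_l}_{L^2}\to0\quad\text{as }l\to\infty.
\]
The function~$f$ has no components of degree above~$m$, so $X_+U_l+X_-U_{l+2}=0$ for $l\geq m$. As in~\cite{PSU}, lemma~\ref{lem:beurling} now gives
\[
\norm{X_+U_l}_{L^2}\leq\norm{X_+U_{l+2}}_{L^2}\leq\norm{X_+U_{l+4}}_{L^2}\leq\cdots.
\]
Thus $X_+U_l=0$ for $l\geq m$, and then also $X_-U_l=0$ by lemma~\ref{lem:beurling}. It follows that $f=X\sum_{l<m}U_l$. Only degrees with the parity of $m-1$ occur in this sum, so it is the restriction to~$SM$ of a smooth symmetric $(m-1)$-tensor field~$v$. Hence $f=\der v$.
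\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:linear}]
Potential fields integrate to zero over closed geodesics. For the converse we may replace~$f$ with~$f^{\mathrm s}$ and lift it to $\Gamma\backslash G/K$. We must show that $f=0$.

Let~$y$ be periodic. By~\eqref{eq:fourierI} and the density of lattice directions, $\hat f_y(\nu,\cdot)$ vanishes on $\ker\nu$ for every~$\nu$. By~\eqref{eq:fourierW} we have $Wf_y=0$. Periodic points are dense by lemma~\ref{lem:flats}, so $\W f=0$. This finishes the proof for $m=0$.

For $m\geq1$ lemma~\ref{lem:poincare} gives $f=\der v+p$, and $I_mp=0$. The polynomial~$p$ then vanishes on a lattice in~$\fa$, hence on~$\fa$, and hence on $K\fa=\fp$. So~$f$ is both solenoidal and potential, which means $f=0$.
\end{proof}

\subsection{Proofs of rigidity and stability}

We first show that the curl along flats controls a solenoidal two-tensor. As in~\cite{IM}, the point is that an open set of flats through a point is enough.

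\begin{lemma}
\label{lem:elliptic}
For every solenoidal symmetric two-tensor field~$h$ of class~$C^2$ there is $c\in\R$ such that $\norm{h-cg_0}_0\leq C\norm{\W h}_\infty$.
\end{lemma}

\begin{proof}
The function $(k,\xi,\eta)\mapsto\W h(yk;\xi,\eta)$ depends linearly on the two-jet of~$h$ at the point~$yK$. By homogeneity it lies in a fixed finite-dimensional $K$-invariant space. Thus~$\W$ is a second order differential operator on~$M$ with values in a vector bundle of finite rank. We claim that $P=(\W,\der\diver)$ has injective principal symbol.

Let $\zeta\in\fp\setminus\{0\}$ and let the quadratic form~$\varphi$ lie in the kernel of the symbol at~$\zeta$. This means that the contraction of~$\varphi$ with~$\zeta$ vanishes and that
\[
\varphi\big(\ip\zeta{k\eta}k\xi-\ip\zeta{k\xi}k\eta\big)=0\quad\text{for all }k\in K,\ \xi,\eta\in\fa.
\]
So~$\varphi$ vanishes on $k\fa\cap\zeta^\perp$ whenever $k\fa\not\subset\zeta^\perp$.

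For each root~$\alpha$ choose a nonzero $\eta_\alpha\in\ker\alpha$. The analytic function $k\mapsto\ip\zeta{k\eta_\alpha}$ is not identically zero, because~$K$ acts irreducibly. Since~$K$ is connected, there is a~$k$ at which all these functions are nonzero. Then $\{\xi\in\fa:k\xi\perp\zeta\}$ is a hyperplane different from every $\ker\alpha$, so it contains a regular vector~$\xi$. The map~\eqref{eq:polar} is a submersion at $(k,\xi)$. Hence every $x\in\zeta^\perp$ near~$k\xi$ lies in $k'\fa$ for some~$k'$ near~$k$, and $k'\fa\not\subset\zeta^\perp$. Thus~$\varphi$ vanishes on an open subset of~$\zeta^\perp$, and therefore on all of~$\zeta^\perp$. Together with the condition on the contraction, this gives $\varphi=0$.

The kernel of~$P$ consists of smooth fields. They are solenoidal, as one sees by pairing $\der\diver h=0$ with~$h$. By lemma~\ref{lem:poincare} they are parallel, and by irreducibility they are multiples of~$g_0$. The elliptic estimate
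\[
\min_{c\in\R}\norm{h-cg_0}_{W^{2,q}}\leq C\norm{Ph}_{L^q}
\]
for some finite $q>n$ and the Sobolev embedding complete the proof.
\end{proof}

In the next two lemmas $g=g_0+h$, and we use the notation
\begin{equation}
j_0=2r+6,\qquad\mu=\norm h_{j_0},\qquad\Delta=\sup_{\gamma\neq1}\abs{\frac{L_g(\gamma)^2}{L_{g_0}(\gamma)^2}-1}.
\end{equation}
We assume that $0<\mu\leq1/2$. Comparing the two metrics shows that $\Delta\leq\norm h_0\leq\mu$.

The marked length spectrum bounds the X-ray transform of~$h$ from below on every closed geodesic, but from above only on one geodesic in each class.

\begin{lemma}
\label{lem:lengths}
Let~$y$ be periodic and $\lambda\in\Lambda_y\setminus\{0\}$. Then
\begin{equation}
\label{eq:lower}
Ih_y(t,\lambda)\geq-\Delta\quad\text{for all }t\in\fa.
\end{equation}
If $\lambda/\abs\lambda$ belongs to a fixed compact set of regular vectors, then
\begin{equation}
\label{eq:upper}
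Ih_y(t,\lambda)\leq\Delta+C\abs\lambda\mu^{3/2}\quad\text{for some }t\in\fa.
\end{equation}
\end{lemma}

\begin{proof}
Put $\ell=\abs\lambda$ and $\xi=\lambda/\ell$. Lift to~$\widetilde M$ and apply an isometry so that the flat is $F=Ao$, which we identify with~$\fa$. The deck transformation corresponding to~$\lambda$ is then $\gamma\in Z\exp\lambda$. The curve $c_t(s)=t+s\lambda$, $0\leq s\leq1$, joins a point to its image under~$\gamma$. Its $g$-energy $\ell^2(1+Ih_y(t,\lambda))$ is therefore at least $L_g(\gamma)^2\geq\ell^2(1-\Delta)$. This proves~\eqref{eq:lower}.

In the rest of the proof all geometric quantities refer to~$g_0$ unless stated otherwise. Let $b_\pm$ be the Busemann functions of the rays $s\mapsto\exp(\pm s\xi)o$. They are smooth and convex, have bounded Hessians, and depend smoothly on the regular vector~$\xi$. They satisfy
\[
b_\pm(z\exp(t)x)=b_\pm(x)\mp\ip\xi t\qquad\text{for }z\in Z,\ t\in\fa.
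\]
The unit vector fields $V=-\nabla b_+$ and $V'=\nabla b_-$ are thus $ZA$-invariant, and both equal~$\xi$ on~$F$. Let $\rho=\min(1,\dist(\cdot,F))$ and let $\pi\colon\widetilde M\to F$ be the nearest point projection, which is smooth and $1$-Lipschitz. We claim that
\begin{equation}
\label{eq:rho}
\rho\leq C\abs{V-V'}\quad\text{and}\quad\abs{\pi_*V-\xi}\leq C\rho.
\end{equation}

The convex function $b_++b_-$ has gradient $V'-V$, which vanishes on~$F$. The normal space of~$F$ is the sum of the root spaces in~$\fp$, and on the space of the root~$\alpha$ the Hessian of $b_++b_-$ is $2\abs{\alpha(\xi)}\geq1/C$ times the metric. By $A$-invariance and compactness, the derivative of $b_++b_-$ along a unit speed geodesic normal to~$F$ is at least $s/C$ at small times~$s$. By convexity it does not decrease afterwards. This gives the first inequality. The second holds because $\pi_*V-\xi$ is smooth, bounded, $A$-invariant and zero on~$F$.

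Let $c\colon[0,1]\to\widetilde M$ be a $g$-geodesic of $g$-length $L_g(\gamma)$ with $c(1)=\gamma c(0)$. The transformation law of~$b_\pm$ gives $\int_0^1\ip{\dot c}V\der s=\int_0^1\ip{\dot c}{V'}\der s=\ell$. Therefore
\begin{equation}
\label{eq:excess}
\int_0^1\abs{\frac{\dot c}\ell-V}^2\der s=\int_0^1\abs{\frac{\dot c}\ell-V'}^2\der s=\frac1{\ell^2}\int_0^1\abs{\dot c}^2\der s-1\leq\frac{1+\mu}{1-\mu}-1\leq4\mu.
\end{equation}
In particular $\int_0^1\abs{\dot c}^2\der s\geq\ell^2$, and so
\begin{equation}
\label{eq:halongc}
\frac1{\ell^2}\int_0^1h(\dot c,\dot c)\,\der s\leq\frac{L_g(\gamma)^2}{\ell^2}-1\leq\Delta.
\end{equation}

By~\eqref{eq:rho} and~\eqref{eq:excess} we have $\int_0^1\rho(c)\,\der s\leq C\mu^{1/2}$. For $t=\pi(c(0))$ it follows that
\[
\abs{\pi(c(s))-c_t(s)}\leq\ell\int_0^1\Big(\abs{\frac{\dot c}\ell-V}+C\rho(c)\Big)\der s\leq C\ell\mu^{1/2}.
\]
The function $\Phi=h(V,V)$ is bounded by~$\mu$ and has Lipschitz constant at most~$C\mu$. Replacing $h(\dot c,\dot c)/\ell^2$ with $\Phi(c)$ in~\eqref{eq:halongc} changes the integral by at most $C\mu^{3/2}$, by~\eqref{eq:excess}. Replacing $\Phi(c)$ with $\Phi(\pi\circ c)$ changes it by at most $C\mu\int\rho(c)\leq C\mu^{3/2}$. Replacing $\Phi(\pi\circ c)$ with $\Phi(c_t)$ changes it by at most $C\ell\mu^{3/2}$. Since $\int_0^1\Phi(c_t)\,\der s=Ih_y(t,\lambda)$ and $\ell\geq1/C$, we obtain~\eqref{eq:upper}.
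\end{proof}

These two one-sided bounds suffice to control the curl. Long closed geodesics equidistribute in their torus, so~\eqref{eq:upper} bounds the mean of~$h_y$. The positivity in~\eqref{eq:lower} then bounds all the Fourier coefficients that enter the curl.

\begin{lemma}
\label{lem:curl}
There is $\beta\in(0,1)$, depending only on $(M,g_0)$, such that
\begin{equation}
\norm{\W h}_\infty\leq C\big(\mu^{1-\beta}\Delta^\beta+\mu^{1+\beta/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\tau=\Delta/\mu+\mu^{1/2}\in(0,2]$. It is enough to prove that $\norm{\W h}_\infty\leq C\mu\tau^\beta$.

\emph{Step 1: Positivity.} Let~$y$ be periodic with $\diam\T_y\leq D$, where $D\geq1$. Write $\Lambda=\Lambda_y$ and $\hat h=\hat h_y$. The flat is totally geodesic, so
\begin{equation}
\label{eq:decay}
\abs{\hat h(\nu,\xi)}\leq C\mu(1+\abs\nu)^{-j_0}\quad\text{for }\abs\xi=1.
\end{equation}
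If $\nu\in\Lambda^*$ is nonzero, a point where $\nu=\pi$ has distance at least $\pi/\abs\nu$ from~$\Lambda$. Hence $\abs\nu\geq\pi/D$. For $R\geq1$ there are therefore at most $C(DR)^r$ frequencies with $\abs\nu\leq R$. A dyadic decomposition gives
\begin{equation}
\label{eq:sums}
\sum_{\nu}(1+\abs\nu)^{-r-1}\leq CD^r,\qquad\sum_{\abs\nu>R}(1+\abs\nu)^{-r-1}\leq CD^r/R.
\end{equation}

Define the quadratic form $Q(\xi)=\hat h(0,\xi)+\Delta\abs\xi^2$. By~\eqref{eq:lower} the function $Ih_y(\cdot,\lambda)+\Delta$ is nonnegative, and by~\eqref{eq:fourierI} its mean is $Q(\lambda/\abs\lambda)$. The Fourier coefficients of a nonnegative function are bounded by its mean. By the density of lattice directions, $Q$ is positive semidefinite and
\begin{equation}
\label{eq:positivity}
\abs{\hat h(\nu,\xi)}\leq\sigma:=\max_{\abs\eta=1}Q(\eta)\quad\text{if }\nu\neq0,\ \nu(\xi)=0,\ \abs\xi=1.
\end{equation}
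Insert the geometric mean of~\eqref{eq:decay} and~\eqref{eq:positivity} into~\eqref{eq:fourierW}, where the term $\nu=0$ vanishes. As $j_0/2-2=r+1$, we obtain for unit vectors~$\xi$ and~$\eta$
\begin{equation}
\label{eq:curlsigma}
\abs{\W h(y;\xi,\eta)}\leq CD^r(\sigma\mu)^{1/2}.
\end{equation}

\emph{Step 2: The mean.} Fix, independently of~$y$, closed convex cones $\mathcal C_1,\dots,\mathcal C_r\subset\fa$ with nonempty interiors. Choose them so narrow that their nonzero elements are regular and that any unit vectors $\xi_i\in\mathcal C_i$ have determinant at least $1/C$ in absolute value. Since $Q^{1/2}$ is a seminorm, $\sigma\leq C\max_iQ(\xi_i)$ for any such vectors.

Every point of~$\fa$ is within distance~$D$ of~$\Lambda$. So each~$\mathcal C_i$ contains linearly independent vectors $\lambda_1,\dots,\lambda_r\in\Lambda$ of length at most~$CD$. Let $R\geq1$ and let~$J$ be the number of frequencies with $0<\abs\nu\leq R$. Consider the $(J+1)^r$ vectors $\sum_ln_l\lambda_l$ with integers $1\leq n_l\leq J+1$. Each of the~$J$ hyperplanes $\ker\nu$ contains at most $(J+1)^{r-1}$ of them. Hence there is $\lambda\in\Lambda\cap\mathcal C_i$ such that
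\[
0<\abs\lambda\leq CD^{r+1}R^r\quad\text{and}\quad\nu(\lambda)\neq0\text{ whenever }0<\abs\nu\leq R.
\]
Put $\xi_i=\lambda/\abs\lambda$. By~\eqref{eq:fourierI}, \eqref{eq:decay} and~\eqref{eq:sums}, we have $\abs{Ih_y(t,\lambda)-\hat h(0,\xi_i)}\leq C\mu D^r/R$ for all~$t$. At the point~$t$ given by~\eqref{eq:upper} this yields
\[
Q(\xi_i)\leq2\Delta+CD^{r+1}R^r\mu^{3/2}+C\mu D^r/R\leq CD^{r+1}\mu\,(\tau R^r+1/R).
\]
The choice $R=(2/\tau)^{1/(r+1)}$ gives $\sigma\leq CD^{r+1}\mu\tau^{1/(r+1)}$. By~\eqref{eq:curlsigma},
\begin{equation}
\label{eq:closedflat}
\abs{\W h(y;\xi,\eta)}\leq CD^{2r+1}\mu\,\tau^{1/(2r+2)}.
\end{equation}

\emph{Step 3: Arbitrary flats.} The function $\W h$ has Lipschitz constant at most~$C\mu$ in~$y$. Put $C_2=(2r+1)C_0$. Lemma~\ref{lem:flats} and~\eqref{eq:closedflat} give
\[
\norm{\W h}_\infty\leq C\mu\big(\eps+\eps^{-C_2}\tau^{1/(2r+2)}\big)\quad\text{for all }0<\eps\leq\eps_0.
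\]
Take $\beta=1/((2r+2)(1+C_2))$ and $\eps=\eps_0(\tau/2)^\beta$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:stability}]
Let $N'>\max(j,j_0)$ be a large integer and put $N=N'+2$. By lemma~\ref{lem:gauge} there is a diffeomorphism~$\phi$ such that $h=\phi^*g-g_0$ is solenoidal and $\norm h_{N'}$ is as small as we wish, provided that~$\eps$ is small. The metrics $\phi^*g$ and~$g$ have the same marked length spectrum. We may assume that $h\neq0$, and we lift it to $\Gamma\backslash G/K$. The quantity~$\Delta$ on this cover is at most three times the supremum in the statement.

Let~$c$ be given by lemma~\ref{lem:elliptic} and put $e=\norm{h-cg_0}_0$. Then $g_0+h$ lies between $(1+c-e)g_0$ and $(1+c+e)g_0$, so $\abs c\leq\Delta+e$. Lemmas~\ref{lem:elliptic} and~\ref{lem:curl} and the bound $\Delta\leq\mu$ give
\begin{equation}
\label{eq:main}
\norm h_0\leq\Delta+C\norm{\W h}_\infty\leq C\big(\mu^{1-\beta}\Delta^\beta+\mu^{1+\beta/2}\big).
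\end{equation}

With $\vartheta=j_0/N'$ we have the interpolation inequality $\mu\leq C\norm h_0^{1-\vartheta}\norm h_{N'}^\vartheta$. Take~$N'$ so large that $(1-\vartheta)(1+\beta/2)\geq1$. Then
\[
\mu^{1+\beta/2}\leq C\norm h_0\norm h_{N'}^{\beta/2},
\]
and for small $\norm h_{N'}$ this term can be absorbed into the left-hand side of~\eqref{eq:main}. What remains is $\norm h_0\leq C\norm h_0^{(1-\vartheta)(1-\beta)}\Delta^\beta$. A second interpolation gives
\[
\norm h_j\leq C\norm h_0^{1-j/N'}\leq C\Delta^{\kappa'},\qquad\kappa'=\frac{\beta\,(1-j/N')}{\beta+\vartheta(1-\beta)}.
\]
Since $\Delta\leq1$ and $\kappa'\to1$ as $N'\to\infty$, the theorem follows.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:rigidity}]
Theorem~\ref{thm:stability} with $j=1$ and $\kappa=1/2$ gives $\phi^*g=g_0$. An isometry between smooth metrics is smooth.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:conjugacy}]
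Since $n\geq3$, the unit tangent bundles have the same fundamental group as~$M$. The conjugacy thus induces an automorphism~$\Theta$ of $\pi_1(M)$. It maps a shortest closed $g$-geodesic in the class of~$\gamma$ to a closed $g_0$-geodesic of the same length in the class of $\Theta(\gamma)$. In nonpositive curvature every closed geodesic is shortest in its class, so $L_g=L_{g_0}\circ\Theta$. By Mostow's rigidity theorem~\cite{Mo}, $\Theta$ is induced up to an inner automorphism by a homothety of $(M,g_0)$. This homothety is an isometry because~$M$ is closed. Hence $L_g=L_{g_0}$, and theorem~\ref{thm:rigidity} applies.
\end{proof}

\end{document}
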